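\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Ad}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Optimal strong approximation for forms of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
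We determine the optimal exponent of strong approximation for nonsingular
forms of degree $d$ in many variables. Local solutions can be approximated,
modulo $M$ and to real precision $\delta$, by integral solutions of size
$(M/\delta)^d$. For a general form size $(M/\delta)^2$ is enough. Both
exponents are best possible. This extends Sardari's theorem on quadratic
forms to every degree. We also prove a sharp analogue for rational curves
with prescribed jets on complex hypersurfaces in at least $3d$ variables.
\end{abstract}
\subjclass[2020]{11P55, 11D72, 14G12, 14J70}

\maketitle

\section{Introduction}

Let $F$ be a nonsingular integral form of degree $d\geq 2$ in $N$ variables.
When $N$ is large in terms of $d$, the work of Birch \cite{Bi} produces
integral solutions of $F(x)=n$ which lie in a prescribed class modulo $M$,
and whose direction is prescribed up to an error $\delta$, provided there is
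no local obstruction. The problem of {\it optimal strong approximation} asks
how large these solutions must be, as a power of $M/\delta$.

For quadratic forms in at least five variables the answer is due to Sardari
\cite{Sa}: size $(M/\delta)^{2+\epsilon}$ suffices, and the exponent $2$
cannot be lowered. A version for quadrics over function fields is in
\cite{SZ}, and the same exponent occurs in the lifting problem for
$\mathrm{SL}_n$ \cite{KV}. Less is known for forms of higher degree. For sums
of $d$-th powers the real part of the problem goes back to Wright \cite{Wr},
and Daemen \cite{Da} reached the exponent $2$ in the direction
$(1,\dots,1)$. For arbitrary nonsingular forms, van Ittersum \cite{vI}
bounds the least solution in a congruence class by a large power of $M$.

The purpose of this paper is to solve the problem in every degree, for forms
in sufficiently many variables. We prove in \S\ref{statement}--\S\ref{circle}
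that size $C(M/\delta)^d$ suffices for every nonsingular form with
$N\geq 2^{d+8}d^4$. With more variables, size $C(M/\delta)^2$ suffices for all
forms in a dense Zariski open set. There is no loss of $\epsilon$, and the
Hardy--Littlewood formula holds as soon as the size exceeds the threshold by
a factor tending to infinity. Both exponents are sharp. In particular, the
exponent of approximation of a smooth projective hypersurface in many
variables, with a rational point, lies between $2$ and $d$. It equals $2$ in
general, and it equals $d$ in the presence of a rational Eckardt point.

The usual treatment of the major arcs loses a power of $M/\delta$ here,
because the exponential sums that occur are incomplete. We apply Poisson
summation instead and keep the nonzero frequencies. As in \cite{Sa}, they
must be close to the normal direction of the hypersurface. The product
formula then forces all of them onto a single rational line. A sum over one
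line can be controlled by a fixed amount of decay for the Fourier transform
of a small piece of the hypersurface, and we prove such decay uniformly, even
where the hypersurface is very flat. On the minor arcs we start from Birch's
estimate and descend through the Taylor expansion of $F$ one degree at a
time. A descent of this kind was used for systems of forms in \cite{BHB}.

The last section treats the parallel question over $\CC(t)$, which asks for
rational curves with prescribed jets. Such curves exist on every rationally
connected variety, see \cite{KMM}, \cite{Ko}, \cite{HT}. For hypersurfaces in
exponentially many variables, Burel \cite{Bu} obtains a degree bound linear
in the total length $m$ of the jets. We show that degree $dm$ suffices
whenever $N\geq 3d$, and that the coefficient $d$ is again optimal.

\section{Reminder on forms and Weyl sums}

\subsection{Notations and general facts}
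The letter $v$ runs over the places of $\QQ$, and $\Ad$ is the ring of
adeles. Vectors carry the maximum norm $|\cdot|_v$, and a vector in $\ZZ_p^N$
is {\it primitive} if its norm is $1$. We write $e(x)=e^{2\pi ix}$, and
$\psi=\prod\psi_v$ for the standard character of $\Ad/\QQ$, with
$\psi_\infty=e$. Measures are normalized so that $\ZZ_p$ and $\Ad/\QQ$ have
volume $1$.

Implied constants may depend on $F$ and on the weight $w$ fixed in
\S\ref{count}. We write $C_v$ for constants of this kind which are
{\it equal to $1$ for all but finitely many $v$}. A {\it bump} is a smooth
function supported in $[-1,1]^l$, each derivative of which is bounded by an
implied constant.

Let $\Psi$ be a form of degree $j\geq 2$ in $l$ variables, over a field of
characteristic zero or greater than $j$. Its {\it rank} $\rk\Psi$ is the
codimension of $\{\nabla\Psi=0\}$ in affine space. Put $m=j-1$ and
consider the multilinear map
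$$\Phi_\Psi(h_1,\dots,h_m)=\partial_{h_1}\cdots\partial_{h_m}\nabla\Psi .$$

\begin{Lemma}\label{rank}
$(i)$ Restricting $\Psi$ to a hyperplane, or adding to it a product of two
forms of positive degree, lowers the rank by at most $2$.

$(ii)$ The zero locus of $\Phi_\Psi$ has codimension at least $\rk\Psi$.
\end{Lemma}

\begin{proof}
All the loci involved are cones. A singular point of the restriction at which
one transverse derivative vanishes is singular for $\Psi$. So is a singular
point of $\Psi+AB$ at which $A=B=0$. This gives $(i)$. For $(ii)$, the zero
locus of $\Phi_\Psi$ meets the diagonal in $\{\nabla\Psi=0\}$.
\end{proof}

\subsection{Weyl differencing}
Let $P$ be a polynomial of degree at most $j$ over $\QQ_v$, with degree $j$
part $\Psi$. Let $u$ be a bump, $B\geq 1$ and $y_0\in\RR^l$. Applying the
Cauchy--Schwarz inequality $m$ times, followed in the last case by Poisson
summation, one gets the standard inequalities
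\begin{align}
\Big|\int_{\ZZ_p^l}\psi_p(P(y))\,dy\Big|^{2^m}
&\leq\vol\{h\in\ZZ_p^{lm}:|\Phi_\Psi(h)|_p\leq 1\},\label{Wp}\\
\Big|\int u(y)e(P(y))\,dy\Big|^{2^m}
&\ll\int_{|h|\leq 2}(1+|\Phi_\Psi(h)|)^{-l-1}dh,\label{Wr}
\end{align}
\begin{multline}\label{Wd}
\Big|B^{-l}\sum_{y\in\ZZ^l}u\Big(\frac{y-y_0}B\Big)e(P(y))\Big|^{2^m}\\
\ll B^{-lm}\sum_{h\in\ZZ^{lm},\,|h|\leq 2B}\ \sum_{c\in\ZZ^l}
(1+B|\Phi_\Psi(h)-c|)^{-l-1}.
\end{multline}

We will use Birch's estimate in the following weakened form.

\begin{Lemma}\label{birch}
Let $F$ be a nonsingular integral form of degree $d$ in $N$ variables. Let
$\gamma\in\RR$, let $P$ be a real polynomial of degree less than $d$, and let
$1\leq U\leq B$. Then either
$$\sum_{y\in\ZZ^N}u\Big(\frac{y-y_0}B\Big)e(\gamma F(y)+P(y))
\ll B^{N+1}U^{-N/(d2^d)},$$
uniformly in $P$ and $y_0$, or there are coprime integers $b,r$ with
$1\leq r\leq U$ and $|r\gamma-b|\leq UB^{-d}$.
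\end{Lemma}

This follows from \cite{Bi}, Lemmas 2.1--2.5 and 3.3; see also \cite{BP}, \S3.
The differencing removes $P$. Expanding $u$ in a Fourier series, or
translating $y$ by an integral vector, only changes $P$.

\subsection{Estimates in families}
The forms we meet will vary with a point, so we need bounds that are uniform
in the form.

\begin{Def}
A {\rm family of rank $R$} consists of compact sets $\cK_v$ of forms over
$\QQ_v$, of degree $j$ in $l$ variables, such that
\begin{itemize}
\item every member of every $\cK_v$ has rank at least $R$,
\item for all but finitely many $p$, the members of $\cK_p$ have coefficients
in $\ZZ_p$ and their reductions have rank at least $R$.
\end{itemize}
\end{Def}

In this subsection constants may depend on the family. The families used
later depend only on $F$.

\begin{Lemma}\label{sublevel}
For $\Psi\in\cK_v$, $z\in\QQ_v^l$ and $t\in|\QQ_v^*|_v$ we have
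$$\vol\{h:|h|_v\leq 1,\ |\Phi_\Psi(h)-z|_v\leq t\}\leq C_v\,t^{R/(2m)}.$$
\end{Lemma}

\begin{proof}
Write $\Phi=\Phi_\Psi$, and let $V(t)$ be the volume for $z=0$. Suppose that
$\widetilde\Phi$ is affine in each $h_i$ and has multilinear part $\Phi$. Then
\begin{equation}\label{affine}
\vol\{|h|_v\leq 1:|\widetilde\Phi(h)|_v\leq t\}\leq c_vV(t),
\qquad c_p=1,\quad c_\infty=2^{lm}.
\end{equation}
Indeed, fix all the variables except $h_1$. The difference of two solutions
satisfies the same inequalities for the part of $\widetilde\Phi$ linear in
$h_1$, after division by $2$ if $v=\infty$. Now repeat with $h_2,\dots,h_m$.
In particular we may assume that $z=0$.

Cut the unit cube into closed cubes of radius $s$, and apply (\ref{affine}) to
each of them after rescaling. If those on which $|\Phi|_v\leq t$ somewhere make
up a proportion $\nu$ of the total, we obtain
\begin{equation}\label{recursion}
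V(t)\leq c_v\,\nu\,V(t/s^m).
\end{equation}

For large $p$ take $s=1/p$ and $t\leq 1/p$. By Lemma \ref{rank} and
B\'ezout's theorem, $\nu\ll p^{-R}$, so $\nu\leq p^{-R/2}$. Iterating
(\ref{recursion}) gives the claim with $C_p=1$.

At each of the remaining places, fix $\Psi_0\in\cK_v$. The cubes meeting the
zero locus of $\Phi_{\Psi_0}$ make up a proportion $O(s^R)$, by \cite{Se},
Th\'eor\`eme 8, for $v=p$ and by \cite{Wo} for $v=\infty$. Fix $s<1$ so that this
proportion is at most $s^{R/2}/c_v$. On the other cubes $|\Phi_\Psi|_v>t_0$,
for some $t_0>0$ and all $\Psi$ near $\Psi_0$. For these $\Psi$ and
$t\leq t_0$ we get $V(t)\leq s^{R/2}V(t/s^m)$, and hence
$V(t)\ll t^{R/(2m)}$. We conclude by the compactness of $\cK_v$.
\end{proof}

By rescaling, the range $|h|\leq 1$ can be replaced by any fixed cube at the real
place.

\begin{Cor}\label{oscillatory}
Let $u$ be a bump if $v=\infty$, and the indicator function of $\ZZ_p^l$ if
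$v=p$. For $\Psi\in\cK_v$, $\lambda\in\QQ_v$ and any polynomial $P$ of degree
less than $j$,
$$\Big|\int u(y)\psi_v(\lambda\Psi(y)+P(y))\,dy\Big|
\leq C_v\max(1,|\lambda|_v)^{-R/(m2^j)}.$$
\end{Cor}

\begin{proof}
Combine Lemma \ref{sublevel} with (\ref{Wp}) or (\ref{Wr}). In the real case,
first sort the points $h$ by the unit cube containing $\lambda\Phi_\Psi(h)$.
\end{proof}

\section{The approximation theorem}\label{statement}

\subsection{Definition and first properties}\label{defs}
Write the Taylor expansion of $F$ as
$$F(a+y)=\sum_{j=0}^dF_j(a;y),$$
where $F_j(a;\cdot)$ is a form of degree $j$.

\begin{Def}
Let $2\leq k\leq d$. A nonsingular form $F$ is {\rm $k$-regular} if
$\rk F_j(a;\cdot)\geq N/2$ for all nonzero $a\in\CC^N$ and all $k\leq j\leq d$.
\end{Def}

\begin{Lemma}\label{generic}
Every nonsingular form is $d$-regular. The $2$-regular forms make up a dense
Zariski open subset of the space of forms of degree $d$.
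\end{Lemma}

\begin{proof}
The first assertion holds because $F_d(a;\cdot)=F$. The pairs $(F,[a])$
violating a rank condition form a closed set, and $[a]$ ranges over a
projective space. Hence the rank conditions are open in $F$, and it is enough
to find one form, possibly singular, which satisfies them.

Take $F=\sum L_i^d$, with $\lfloor 3N/2\rfloor$ linear forms of which any $N$
are independent. Then $F_j(a;\cdot)=\binom dj\sum L_i(a)^{d-j}L_i^j$ has
$N'$ nonzero terms, where $N/2\leq N'\leq 3N/2$. If $N'\leq N$, its rank is
$N'$. Otherwise it is the restriction of a nonsingular diagonal form in $N'$
variables to a subspace of dimension $N$. By Lemma \ref{rank} its rank is then at
least $2N-N'\geq N/2$.
\end{proof}

The closed sets in this proof are defined over $\ZZ$, so an integral
$k$-regular form remains $k$-regular modulo all but finitely many primes.
Therefore, for $k\leq j\leq d$, the forms $F_j(a;\cdot)$ make up a family of
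rank $N/2$, where $a$ is primitive if $v=p$ and $\frac12\leq|a|\leq 2$ if $v=\infty$.

\subsection{The counting function}\label{count}
Until the end of \S\ref{circle} we assume that $F$ is integral and $k$-regular,
and that
\begin{equation}\label{variables}
N\geq 2^{d+8}d^4(4d)^{2(d-k)}.
\end{equation}
Fix a smooth function $w\geq 0$ supported in $[-1,1]^N$, with $w(0)>0$. In
\S\ref{patch} we will choose a positive integer $M_0$ and a small $\delta_0>0$,
both depending only on $F$. Consider the following data:
\begin{itemize}
\item an integer $n$, a positive multiple $M$ of $M_0$, and a number
$0<\delta\leq\delta_0$,
\item a number $X\geq 1$ and a vector $a_\infty\in\RR^N$ with $|a_\infty|=1$ and
$F(Xa_\infty)=n$,
\item for each $p\mid M$, a primitive $a_p\in\ZZ_p^N$ with $F(a_p)=n$.
\end{itemize}
Let $a\in\ZZ^N$ be congruent to $a_p$ modulo $M\ZZ_p$ for every $p\mid M$, and put
$$Y=M/\delta,\qquad B=X/Y,\qquad T=X/Y^k.$$
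We wish to estimate
$$\cN=\sum_{\substack{x\in\ZZ^N,\ F(x)=n\\ x\equiv a\bmod M}}
w\Big(\frac{x/X-a_\infty}\delta\Big).$$

It is convenient to treat all places alike. Put
$$(X_\infty,\eta_\infty,w_\infty)=(X,\delta,w),\qquad
(X_p,\eta_p,w_p)=(1,M,1_{\ZZ_p^N}),$$
and set $a_p=0$ for $p\nmid M$. Let $\varepsilon_v=|\eta_v|_v\leq 1$, so that
$\prod\varepsilon_v=1/Y$. Let $\cV$ be the set consisting of $\infty$ and the
primes dividing $M$. For $\alpha\in\QQ_v$ and $\theta\in\QQ_v^N$ define
\begin{equation}\label{J}
J_v(\alpha,\theta)=\int w_v(y)\,\psi_v\big(\alpha(F(x)-n)+\theta\cdot x\big)\,dy,
\qquad x=X_v(a_v+\eta_vy).
\end{equation}
The local densities are $\sigma_v=\int_{\QQ_v}J_v(\alpha,0)\,d\alpha$.

The main result of the paper is the following. Its proof occupies
\S\ref{local} and \S\ref{circle}.

\begin{Thm}\label{main}
If $T$ is larger than a constant depending only on $F$ and $w$, then
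$$\cN=\big(1+O(T^{-1})\big)B^N\prod_v\sigma_v,\qquad\text{and}\qquad
B^N\prod_v\sigma_v\asymp X^{N-d}Y^{1-N}.$$
\end{Thm}

Applying it to $MM_0$ and $\delta\delta_0$, with $X=|\xi|$, we obtain

\begin{Cor}\label{existence}
There is a constant $C=C(F)$ with the following property. Let $n\in\ZZ$,
$M\geq 1$ and $0<\delta\leq 1$. Let $\xi\in\RR^N$ and primitive vectors
$a_p\in\ZZ_p^N$, one for each prime, be solutions of $F=n$. If
$$|\xi|\geq C(M/\delta)^k,$$
then there is $x\in\ZZ^N$ with $F(x)=n$, $|x-\xi|\leq\delta|\xi|$, and
$x\equiv a_p$ modulo $M\ZZ_p$ for all $p$.
\end{Cor}

\subsection{Optimality}
Let $Z\subset\PP^{N-1}$ be the hypersurface $F=0$, and suppose that
$Z(\QQ)\neq\emptyset$. Define $\omega(Z)$ to be the infimum of the numbers
$\omega$ with the following property: for every $(z_v)\in\prod Z(\QQ_v)$, every $M\geq 1$
and every $0<\delta\leq 1$, there is a rational point of height
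$O((M/\delta)^\omega)$ which is congruent to each $z_p$ modulo $M\ZZ_p$ and lies
within $\delta$ of $z_\infty$.

Recall that $P\in Z$ is an {\it Eckardt point} if the tangent hyperplane section
at $P$ is a cone with vertex $P$. Equivalently, $F_1(P;\cdot)$ divides
$F_j(P;\cdot)$ for all $1\leq j<d$. An example is the point $(1,1,0,\dots,0)$ for
the form $x_1^d-x_2^d+x_3^d+\dots+x_N^d$.

\begin{Cor}\label{exponent}
$(i)$ If $N\geq 2^{d+8}d^4$, then $2\leq\omega(Z)\leq d$ for every smooth $Z$
with a rational point. If $Z$ has a rational Eckardt point, then $\omega(Z)=d$.

$(ii)$ If moreover $N\geq 2^{d+8}d^4(4d)^{2d-4}$ and $F$ lies in the dense open
set of Lemma \ref{generic}, then $\omega(Z)=2$.
\end{Cor}

\begin{proof}
The upper bounds follow from Corollary \ref{existence} with $n=0$.

For the lower bounds, let $P$ be a primitive integral zero of $F$, and suppose
that $L=F_1(P;\cdot)$ divides $F_j(P;\cdot)$ for $1\leq j<i$. This always holds
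for $i=2$, and it holds for $i=d$ at an Eckardt point. Take $z_p=P$ for all
$p$. Since $Z(\RR)$ is Zariski dense, we can fix $z_\infty$ and $\delta$ so
that $L$ has no zero within $\delta$ of $z_\infty$.

Let $M$ be a large prime. An approximating point has primitive coordinates
$x=\lambda P+My$, with $\lambda\in\ZZ$ prime to $M$. In $\ZZ_M$ we have
$$0=F(x)\equiv ML(y)\big(\lambda^{d-1}+M(\cdots)\big)\pmod{M^i}.$$
As $L(P)=0$, the nonzero integer $L(x)=ML(y)$ is divisible by $M^i$. Hence
$|x|\gg M^i$.
\end{proof}

\begin{Rmk}
$(a)$ The exponent $d$ is also needed at the real place, and for definite forms.
Take $F=\sum x_i^d$ and $\xi=(n^{1/d},0,\dots,0)$. A solution with
$|x-\xi|\leq\delta|\xi|$ and $\delta\leq 1$ has $|x_1-n^{1/d}|\ll\delta^d|\xi|$. If
$n^{1/d}$ is at distance at least $1/4$ from the integers, this forces
$|\xi|\gg\delta^{-d}$.

$(b)$ We have not tried to optimize (\ref{variables}). Nor do we determine
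$\omega(Z)$ for every special $Z$; for a $k$-regular form we only get
$2\leq\omega(Z)\leq k$.
\end{Rmk}

\section{Local estimates}\label{local}

For $\alpha\in\Ad$ and $2\leq j\leq d$ put
$$h_{j,v}(\alpha)=\max(1,|\alpha_vX_v^d\eta_v^j|_v),\qquad
H_j(\alpha)=\prod_vh_{j,v}(\alpha).$$
These measure the size of the degree $j$ part of the phase in (\ref{J}). Put
$$\kappa=\frac N{3d2^d},\qquad A=\frac\kappa{3d^2}.$$
By (\ref{variables}) we have $A\geq 20d+6$. Corollary \ref{oscillatory} holds
with exponent $\kappa$ for every family of rank $N/3$ and degree at most $d$.

We will repeatedly use the following remark. If a power series $P$, convergent
on $\ZZ_p^l$, has coefficients of norm at most $\Lambda\geq 1$, then
\begin{equation}\label{vanish}
\int_{\ZZ_p^l}\psi_p(z\cdot y+P(y))\,dy=0\qquad\text{when }|z|_p>\Lambda.
\end{equation}
To see this, translate $y$ by vectors of norm at most $p/|z|_p$, which does not
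change $\psi_p(P(y))$.

\subsection{Oscillatory integrals}

\begin{Lemma}\label{L1}
For all $v$, $\alpha$ and $\theta$ we have
$|J_v(\alpha,\theta)|\leq C_v\,h_{k,v}(\alpha)^{-A}$.
\end{Lemma}

\begin{proof}
If $v\notin\cV$, apply Corollary \ref{oscillatory} to the leading form $F$.
Let $v\in\cV$, put $\Lambda_j=|\alpha X_v^d\eta_v^j|_v$, and assume that
$\Lambda_k>1$. The numbers $\Lambda_j$ decrease with $j$.

Suppose we cut the domain into pieces of radius $1/s$, where
$s^{k+1}\geq\Lambda_k$, using a smooth partition of unity if $v=\infty$. Rescale
a piece to unit size. The terms of degree greater than $k$ in the phase
then have integral coefficients if $v=p$, and can be absorbed into the bump if
$v=\infty$. The term of degree $k$ is a member of the family
$F_k(b;\cdot)$ of \S\ref{defs}, multiplied by a number of norm $\Lambda_k/s^k$. Hence
$$|J_v|\leq C_v\max(1,\Lambda_k/s^k)^{-\kappa}.$$
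For $v=\infty$ take $s=\Lambda_k^{1/(k+1)}$. For $v=p$ and
$\Lambda_k\geq p^{2k(k+1)}$ take the least admissible power of $p$. In both cases
$\Lambda_k/s^k\geq\Lambda_k^{1/(2k+2)}$, which is enough.

It remains to treat $v=p$ with $\Lambda_k<p^{2k(k+1)}$. Let $j\leq d$ be the largest index
with $\Lambda_j>1$. Since $j\geq k$, Corollary \ref{oscillatory} applies to
$F_j(a_p;\cdot)$ and gives $|J_p|\leq C_pp^{-\kappa}$. As $2k(k+1)\leq 3d^2$, this is at most
$C_p\Lambda_k^{-A}$.
\end{proof}

\subsection{The Fourier transform of a small patch}\label{patch}
We first describe the level sets of $F$ as graphs. Let $|b|_v=1$, and number the
coordinates so that $|\partial_1F(b)|_v=|\nabla F(b)|_v$. This number is bounded
below, and equals $1$ for almost all $v$. Near $z=0$ the equation $F(b+z)=F(b)$
is equivalent to
$$z_1=G(z')=\sum_{j\geq 1}G_j(z'),\qquad z'=(z_2,\dots,z_N).$$
Here $G_j$ is a form of degree $j$ depending continuously on $b$, with
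coefficients of norm at most $C_v^{j-1}$. Comparing terms of degree $k$ gives
$$-\partial_1F(b)\,G_k(z')=F_k\big(b;G_1(z'),z'\big)+\sum_{i=2}^{k-1}G_i(z')A_i(z')$$
for some forms $A_i$ of degree $k-i$. By Lemma \ref{rank},
$\rk G_k\geq N/2-2(k-1)\geq N/3$, and the same argument applies modulo almost all primes.
Thus the forms $G_k$ make up a family of rank $N/3$.

For $v\in\cV$ take $b=a_v$, and put
$$g(y)=\eta_v^{-1}\big(F(a_v+\eta_vy)-F(a_v)\big),\qquad
\gamma(y')=\eta_v^{-1}G(\eta_vy').$$
Choose $\delta_0$ small. Let $M_0$ be a product of high powers of the finitely
many exceptional primes for $F$ and for the families above. Then we have the
following.
\begin{itemize}
\item The functions $(g,y')$ are coordinates on $|y|_v\leq 1$, and $g=0$ is the graph
$y_1=\gamma(y')$.
\item For $v=p$, the series $\gamma$ has integral coefficients, and
$|\partial_1g|_p=|\nabla F(a_p)|_p$.
\item For $v=\infty$, we have $|\partial_1g|\asymp 1$ and $|\nabla\gamma|\leq 2$,
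and all derivatives of $\gamma$ are bounded.
\item For $p\nmid M$, Lemma \ref{L1} holds with $C_p=1$.
\end{itemize}

\begin{Prop}\label{L2}
Put $\mu_v(\theta)=\int_{\QQ_v}J_v(\alpha,\theta)\,d\alpha$. Then $\sigma_v>0$,
$\prod_v\sigma_v\asymp YX^{-d}$, and
$$|\mu_v(\theta)|\leq C_v\,\sigma_v\max(1,|X_v\eta_v^k\theta|_v)^{-3}.$$
\end{Prop}

\begin{proof}
Suppose first that $p\nmid M$. By Lemma \ref{L1},
$|\sigma_p-1|\leq p^{1-A}$. If $|\theta|_p\leq 1$, then $\mu_p(\theta)=\sigma_p$.
Otherwise only $|\alpha|_p\geq|\theta|_p$ contributes, by (\ref{vanish}), and so
$|\mu_p(\theta)|\leq|\theta|_p^{1-A}\leq\sigma_p|\theta|_p^{-3}$.

Now let $v\in\cV$, and put $\tau=X_v\eta_v\theta$. Up to a factor of absolute
value one, $\mu_v(\theta)$ equals $|X_v^d\eta_v|_v^{-1}I(\tau)$, where
\begin{align}
I(\tau)&=\int_{\QQ_v}\int w_v(y)\psi_v(\beta g(y)+\tau\cdot y)\,dy\,d\beta\label{I1}\\
&=\int\frac{w_v}{|\partial_1g|_v}(\gamma(y'),y')\;
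\psi_v\big(\tau_1\gamma(y')+\tau'\cdot y'\big)\,dy'.\label{I2}
\end{align}
The second equality is Fourier inversion in the coordinate $g$. It shows that
$|I(\tau)|\leq I(0)\asymp 1$, and that $I(0)=1$ for almost all $v$. This gives the
assertions about the densities. It remains to prove that
$|I(\tau)|\leq C_v\rho^{-3}$ when $\rho=|\tau|_v\varepsilon_v^{k-1}$ exceeds $1$. At
$\infty$ and at the exceptional primes we may assume that $\rho$ is large.

{\it Case $\varepsilon_v\geq\rho^{-4}$}: We use (\ref{I1}). If $v=p$, the range
$|\beta|_p<|\tau|_p$ contributes nothing, by (\ref{vanish}). If $v=\infty$, the
range $|\beta|\leq c|\tau|$ contributes $O(|\tau|^{-3})$ for small $c$, by
integration by parts. On the remaining range the inner integral is at most
$C_v(|\beta|_v\varepsilon_v^{k-1})^{-A}$, by Lemma \ref{L1}. This range
contributes at most $C_v\varepsilon_v^{1-k}\rho^{1-A}\leq C_v\rho^{-3}$.

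{\it Case $\varepsilon_v<\rho^{-4}$}: We use (\ref{I2}). If $v=p$ and
$|\tau_1|_p<|\tau|_p$, the integral vanishes by (\ref{vanish}). If $v=\infty$ and
$|\tau_1|\leq|\tau|/4$, it is $O(|\tau|^{-3})$ by integration by parts.
Otherwise, consider
$$\tau_1\gamma=\sum_j\tau_1\eta_v^{j-1}G_j.$$
Since $|\tau|_v\varepsilon_v^k<\rho^{-3}$, the terms with $j>k$ are integral if
$v=p$, and can be absorbed into the bump if $v=\infty$. The coefficient of $G_k$
has norm $\rho$ if $v=p$, and at least $\rho/4$ if $v=\infty$. Corollary
\ref{oscillatory} now gives $|I(\tau)|\leq C_v\rho^{-\kappa}$.
\end{proof}

\section{The circle method}\label{circle}

In this section we prove Theorem \ref{main}. For $\alpha\in\Ad$ put
$$S(\alpha)=\sum_{x\equiv a\bmod M}w\Big(\frac{x/X-a_\infty}\delta\Big)
\psi\big(\alpha(F(x)-n)\big),$$
so that $\cN=\int_{\Ad/\QQ}S(\alpha)\,d\alpha$. Define
$$Q=X^{1/(10d)},\qquad\fM=\{\alpha\in\Ad:H_k(\alpha)\leq Q\}.$$
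Since $X=TY^k$ and $T$ is large, $Q$ is large, and
\begin{equation}\label{sizes}
B=TY^{k-1}\geq\max(Y,X^{1/2}),\qquad Q^{10}\leq TY.
\end{equation}
The image of $\fM$ in $\Ad/\QQ$ and its complement are treated separately.

\subsection{Minor arcs}

\begin{Prop}\label{minor}
If $\alpha\notin\QQ+\fM$, then $S(\alpha)\ll B^NX^{-d-1}$.
\end{Prop}

The descent from one degree to the next is provided by the following lemma,
which is proved at the end of this subsection. It is not needed when $k=d$.

\begin{Lemma}\label{descent}
Let $k\leq j<d$ and $1\leq U\leq Q$. If $H_{j+1}(\alpha)\leq U$ and
$H_j(\alpha)>U^{16d^2}$, then $S(\alpha)\ll B^NU^{-N/2^d}$.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{minor}]
Put $Q_k=Q$ and $Q_{j+1}=Q_j^{1/(16d^2)}$. By (\ref{variables}),
$Q_d^{N/(d2^d)}\geq X^{d+2}$.

After translating $\alpha$ by a rational number, we may assume that
$\alpha_p\in\ZZ_p$ for all $p$. Write $x=a+My$. Then $S(\alpha)$ is a sum as in Lemma
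\ref{birch}, with $\gamma=\alpha_\infty M^d$. We apply that lemma with $U=Q_d$.
Its first alternative is the required bound. In the second alternative, replace
$\alpha$ by $\alpha-b/(rM^d)$. Then $\prod_ph_{d,p}(\alpha)=r$ and
$h_{d,\infty}(\alpha)\leq Q_d/r$, so that $H_d(\alpha)\leq Q_d$.

On the other hand $H_k(\alpha)>Q_k$, by hypothesis. Hence there is an index
$k\leq j<d$ with $H_{j+1}(\alpha)\leq Q_{j+1}$ and $H_j(\alpha)>Q_j$. Lemma
\ref{descent}, with $U=Q_{j+1}\geq Q_d$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descent}]
Put $r=\prod_ph_{j+1,p}(\alpha)$ and $s=h_{j+1,\infty}(\alpha)$, so that $r$ is
an integer and $rs\leq U$. Split the sum into classes modulo $Mr$, and split $w$
into $O(s^N)$ bumps rescaled to radius $1/s$. This gives $O((rs)^N)$ pieces. In each of
them $x=x_0+Mry$, with $x_0\equiv a\bmod M$, and the weight is
$u((y-y_0)/B')$, where $B'=B/(rs)\geq 1$. Define $b_\infty$ by
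$Xb_\infty=x_0+Mry_0$. Then $\frac12\leq|b_\infty|\leq 2$.

Expand $F$ around $x_0$ at the finite places, and around $Xb_\infty$ at the real
place. By the choice of $r$ and $s$, the terms of degree greater than $j$ are
integral at each $p$, and can be absorbed into $u$ at $\infty$. The piece therefore
takes the form $\Sigma=\sum_yu((y-y_0)/B')e(P(y))$, where $P$ is a real
polynomial of degree at most $j$ whose degree $j$ part is
$$\gamma F_j(b_\infty;y/B')+\frac bqF_j(x_0;y).$$
Here $b$ is prime to $q$, and
$$\gamma=\alpha_\infty X^d(\delta/s)^j,\qquad q=\prod_p\max(1,|\alpha_p(Mr)^j|_p).$$
Every prime factor $p$ of $q$ divides $M$, so $x_0$ is primitive at $p$. Put
$\lambda=\max(1,|\gamma|)$ and $H=q\lambda$. Using (\ref{sizes}) we find
\begin{equation}\label{Hbounds}
U^{-j}H_j(\alpha)\leq H\leq H_j(\alpha)\leq YU,\qquad H/B'\leq U^2.
\end{equation}

Let $m=j-1$, and let $\Phi_\infty$ and $\Phi_0$ be the multilinear maps attached to
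$F_j(b_\infty;\cdot)$ and $F_j(x_0;\cdot)$. By (\ref{Wd}),
$$\big|\Sigma/B'^N\big|^{2^m}\ll B'^{-mN}\sum_{|h|\leq 2B'}\
\sum_{\nu\equiv b\Phi_0(h)\bmod q}
\big(1+|\gamma\Phi_\infty(h/B')+B'\nu/q|\big)^{-N-1}.$$
We sort the terms by $\nu\in\ZZ^N$ and by the integral part $t\in\ZZ^N$ of
$\gamma\Phi_\infty(h/B')$. Note that $|t|\ll\lambda$.

Fix $\nu$ and $t$, and apply Lemma \ref{sublevel} with $R=N/2$. At the primes
dividing $q$, it shows that $h$ lies in $O(q^{mN-N/(4d)})$ classes modulo $q$.
The function $\gamma\Phi_\infty$ varies by $O(1)$ on a cube of side $1/\lambda$. So
at the real place the lemma shows that $h/B'$ lies in $O(\lambda^{mN-N/(4d)})$ cubes of a grid
of that side. A class and a cube together account for $O((1+B'/H)^{mN})$ values of $h$.
The number of $h$ belonging to $(\nu,t)$ is therefore
$$\ll(B'+H)^{mN}H^{-N/(4d)}.$$
Moreover, any unit cube contains $t+B'\nu/q$ for $O((1+H/B')^N)$ pairs
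$(\nu,t)$. Summing over the unit cubes and using (\ref{Hbounds}), we conclude that
$$\big|\Sigma/B'^N\big|^{2^m}\ll(1+H/B')^{jN}H^{-N/(4d)}
\ll U^{3dN}H_j(\alpha)^{-N/(4d)}\leq U^{-N}.$$
The lemma follows on adding up the pieces.
\end{proof}

\subsection{Major arcs}
The set $\fM$ injects into $\Ad/\QQ$. Indeed, if two of its points differed by
$t\in\QQ^*$, the product formula would give
$$X\leq X^dY^{-k}=\prod_v|tX_v^d\eta_v^k|_v\leq 2Q^2,$$
which is false. Sorting the adeles by $r=\prod_ph_{k,p}$, we also see that for
$U\geq 1$
\begin{equation}\label{measure}
\vol\{H_k\leq U\}=Y^kX^{-d}\sum_{r\leq U}\varphi(r)\frac{2U}r\leq 2U^2Y^kX^{-d}.
\end{equation}

Poisson summation over $\QQ^N\subset\Ad^N$ gives
$$S(\alpha)=B^N\sum_{\theta\in\QQ^N}J(\alpha,\theta),\qquad
J(\alpha,\theta)=\prod_vJ_v(\alpha_v,\theta).$$
The linear part of the phase in (\ref{J}) is $z_v\cdot y$, where
$$z_v=X_v\eta_v\theta+\alpha_vX_v^d\eta_v\nabla F(a_v).$$
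Let $\Theta$ consist of $0$ and of all $\theta\in\QQ^N$ such that, for some
$\alpha\in\fM$,
\begin{equation}\label{support}
|z_p|_p\leq h_{2,p}(\alpha)\ \text{ for all }p,\qquad
|z_\infty|\leq Q\,h_{2,\infty}(\alpha).
\end{equation}

The other frequencies are negligible. To see this, fix $\alpha\in\fM$. By
(\ref{vanish}), $J(\alpha,\theta)=0$ unless the conditions at the finite places
hold. When they do, $z_\infty$ lies in a fixed translate of
$(B/\prod_ph_{2,p})\ZZ^N$, and $B/\prod_ph_{2,p}\geq B/(QY^{k-2})\geq 1$. If the
condition at $\infty$ fails, integration by parts gives
$J_\infty\ll_L|z_\infty|^{-L}$ for every $L$. Hence
\begin{equation}\label{negligible}
\sum_{\theta\notin\Theta}|J(\alpha,\theta)|\ll X^{-d-1}\qquad(\alpha\in\fM).
\end{equation}

For $\theta\in\QQ^N$ put $E(\theta)=\prod_v\max(1,|X_v\eta_v^k\theta|_v)$.

\begin{Lemma}\label{line}
The set $\Theta$ lies on a line through the origin. Moreover,
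$$\#\Theta\ll Q^4,\qquad\sum_{\theta\in\Theta\setminus\{0\}}E(\theta)^{-3}\ll T^{-2}.$$
\end{Lemma}

\begin{proof}
Let $\theta$ and $\alpha$ satisfy (\ref{support}), and write $h_v=h_{k,v}(\alpha)$.
Then
\begin{equation}\label{split}
X_v\eta_v\theta=\lambda_v\nabla F(a_v)+z_v,\qquad
|\lambda_v|_v\leq h_v\varepsilon_v^{1-k},\quad|z_v|_v\leq h_v\varepsilon_v^{2-k},
\end{equation}
except that the last bound has an extra factor $Q$ at $\infty$. Let $\theta'$ and
$\alpha'$ be a second such pair, and let $\Delta\in\QQ$ be a coordinate of
$\theta\wedge\theta'$. The two gradient terms have zero wedge product, so
$$|X_v^2\eta_v^2\Delta|_v\leq h_vh_v'\varepsilon_v^{3-2k},$$
with an extra factor $O(Q^2)$ at $\infty$. If $\Delta\neq 0$, the product formula
gives $B^2\ll Q^4Y^{2k-3}$, that is, $T^2Y\ll Q^4$. This contradicts
(\ref{sizes}). Hence $\Theta\subset\QQ c$ for some $c\in\ZZ^N$ with coprime
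coordinates.

Write a nonzero element of $\QQ c$ as $\theta=bc/(rM^k)$, with $b$ and $r\geq 1$
coprime. Then
$$E(\theta)=\max(r,|b||c|T)\geq\max(r,|b|T).$$
For $\theta\in\Theta$ we have $E(\theta)\ll Q^2$ by (\ref{split}), which bounds
$\#\Theta$. Finally,
$$\sum_{b\neq 0}\sum_{r\geq 1}\max(r,|b|T)^{-3}\ll\sum_{b\neq 0}(|b|T)^{-2}\ll T^{-2}.
\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{minor} and (\ref{negligible}),
$$B^{-N}\cN=\sum_{\theta\in\Theta}\int_\fM J(\alpha,\theta)\,d\alpha+O(X^{-d-1}).$$
Lemma \ref{L1} gives $J(\alpha,\theta)\ll H_k(\alpha)^{-A}$. By (\ref{measure}) and
Lemma \ref{line}, extending all the integrals to $\Ad$ introduces an error
$$\ll Q^{6-A}Y^kX^{-d}\leq X^{-d-1},$$
because $A\geq 20d+6$ and $Y^k\leq X$. The extended integrals converge absolutely
and equal $\prod_v\mu_v(\theta)$. Proposition \ref{L2} and Lemma \ref{line} now give
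$$B^{-N}\cN=\big(1+O(T^{-2})\big)\prod_v\sigma_v+O(X^{-d-1}).$$
Since $\prod\sigma_v\asymp YX^{-d}$ and $T\leq X$, the theorem follows.
\end{proof}

\section{Rational curves with prescribed jets}

In this section $Z\subset\PP^{N-1}$ is a smooth complex hypersurface $F=0$ of degree
$d\geq 2$, and $N\geq 3d$. The modulus is replaced by an effective divisor $D$ on
$\PP^1$, and the logarithmic height by the degree of a curve. The proofs use the
smoothing of combs from \cite{KMM} and \cite{GHS}, and are independent of the
previous sections.

\subsection{Very free curves of degree $d$}

\begin{Prop}\label{veryfree}
For every $P\in Z$ there is a map $c:\PP^1\to Z$ of degree $d$ such that
$c(0)=P$ and $c^*T_Z$ is ample.
\end{Prop}

\begin{proof}
The normal bundle of a line $\ell\subset Z$ fits into an exact sequence
$$0\longrightarrow N_\ell\longrightarrow\cO(1)^{N-2}\longrightarrow\cO(d)
\longrightarrow 0.$$
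Hence $h^1(N_\ell(-2))=d-1$. Also, $\ell$ is free if and only if the partial
derivatives of $F$ span $H^0(\ell,\cO(d-1))$.

We first bound the family of nonfree lines; compare \cite{BR}. Let $\phi$ be a nonzero
functional on binary forms of degree $d-1$, and consider the cone of pairs
$(x,y)\in\CC^{2N}$ with $\phi(\nabla F(sx+ty))=0$. Choose $s_0,t_0$ with
$\phi((s_0s+t_0t)^{d-1})\neq 0$. The cone meets the subspace
$\{(s_0x,t_0x)\}$ only at the origin, so its dimension is at most $N$. Letting
$[\phi]$ vary in $\PP^{d-1}$, we see that the nonfree lines with a marked point form
a family of dimension at most $N+d-4$.

Call $z\in Z$ {\it bad} if the nonfree lines through $z$ form a family of
dimension at least $N-d-2$. The bad points form a closed set of dimension at most
$2d-2$. For any $z$, the scheme of lines through $z$ is cut out in
$\PP(T_zZ)=\PP^{N-3}$ by forms of degrees $2,\dots,d$. Its components therefore
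have dimension at least $N-d-2$. If $z$ is not bad, the free lines are dense in
this scheme, and they are smooth points at which its dimension is $N-d-2$. The scheme is then a
reduced complete intersection and lies in no hyperplane. Thus the directions of
the free lines through $z$ span $T_zZ$.

The lines through $P$ sweep out a set of dimension at least $N-d-1>2d-2$. So we
can choose a line $\ell\ni P$ whose general point is not bad. Attach free lines
$\ell_1,\dots,\ell_{d-1}$ to $\ell$ at general points, obtaining an immersed comb $C$. By
\cite{GHS}, Lemma 2.6, $E=N_C|_\ell$ is the sheaf of sections of $N_\ell$ with at
most simple poles in the directions of the teeth. Hence $H^0(E^\vee)$ consists of the
sections of $N_\ell^\vee$ which annihilate these directions. We have
$h^0(N_\ell^\vee)=d-1$ by duality. By the spanning property, the teeth can be chosen
one after another so that each lowers this dimension by one. Then
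$H^1(E(-2))=0$.

The bundles $N_C|_{\ell_i}$ are globally generated, since the teeth are free. It
follows that $N_C(-P)$ is globally generated, and that $H^1(N_C(-P-P'))=0$ for a
general $P'\in\ell$. So $C$ deforms to an immersed smooth rational curve of degree $d$
through $P$ with ample normal bundle. The pull-back of $T_Z$ to this curve is ample.
\end{proof}

\subsection{Interpolation}

\begin{Thm}\label{jets}
Let $D\subset\PP^1$ be an effective divisor of degree $m$. Every morphism
$D\to Z$ extends to a morphism $\PP^1\to Z$ of degree $dm$. If $Z$ has an Eckardt
point, then for every $m$ there are such data which admit no extension of degree
less than $d(m-1)$.
\end{Thm}

\begin{proof}
Write $D=\sum m_it_i$, with $t_i\neq\infty$, and let $P_i\in Z$ be the image of $t_i$.
Choose $c_i$ through $P_i$ as in Proposition \ref{veryfree}. By ampleness, the
deformations of $c_i$ fixing $c_i(0)$ move $c_i(\infty)$ over a dense open subset of
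$Z$. We may therefore assume that all the points $c_i(\infty)$ are equal to one point $O$.

Blow up the points $(t_i,0)$ of $\PP^1\times\CC$, with coordinates $(t,s)$. The
fiber $C_0$ over $s=0$ is a comb, and $u_i=(t-t_i)/s$ is a coordinate on its
$i$-th tooth. The divisor $\cD=\sum m_i\{u_i=0\}$ is finite and flat over $\CC$.
It maps to $D$, and hence to $Z$. Define $f:C_0\to Z$ by contracting the handle to
$O$ and setting $f=c_i(u_i^{m_i})$ on the $i$-th tooth. Then $f$ agrees with the
given map on $\cD\cap C_0$, since both are constant on each connected component.

The bundle $f^*T_Z$ is trivial on the handle, and its summands on the $i$-th tooth
have degree at least $m_i$. Hence $H^1(C_0,f^*T_Z(-\cD))=0$. By \cite{Ko}, II.1.7,
the relative scheme of maps extending $\cD\to Z$ is smooth over $\CC$ at $f$. It
therefore has a point over some $s\neq 0$, which is the required extension.

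Finally, let $P$ be an Eckardt point. The equation $L$ of the tangent hyperplane
vanishes on $Z$ to order $d$ at $P$. Send $m-1$ distinct points of $\PP^1$ to $P$,
and one more to a point where $L\neq 0$. The pull-back of $L$ under any extension is
nonzero, and has at least $d(m-1)$ zeros counted with multiplicity.
\end{proof}

\begin{Rmk}
The hypothesis $N\geq 3d$ enters only through Proposition \ref{veryfree}. We do
not know whether that proposition, and with it Theorem \ref{jets}, holds for all
smooth Fano hypersurfaces.
\end{Rmk}

\end{document}
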